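\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\def\pa{\partial}
\def\les{\lesssim}
\def\si{\sigma}
\def\ep{\epsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\Lb{\underline{L}}
\def\E{\mathcal{E}}
\def\Q{\mathcal{Q}}
\def\K{\mathcal{K}}
\def\X{\mathcal{X}}
\def\bX{\bar{\mathcal{X}}}
\def\cR{\mathcal{R}}
\def\R{\mathbb{R}}
\def\sE{\mathsf{E}}
\def\sw{\mathsf{w}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fm{\mathfrak{m}}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{Dispersion of large solutions of the massive Maxwell-Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth finite energy solution of the massive Maxwell-Klein-Gordon system on $\R^{3+1}$ disperses. For $2<p<6$ the scalar field tends to zero in $L^p(\R^3)$, and a global $L^q_tL^p_x$ norm, with $q<\infty$, is bounded by a constant times the square root of the energy. No smallness, symmetry or weighted norm is assumed. For spherically symmetric data of arbitrary size and charge with finite weighted energy we also prove asymptotic completeness: in the energy norm, the solution approaches a free Klein-Gordon profile corrected by an explicit logarithmic phase. The first result follows from a covering argument over tubes of all widths and directions in spacetime. The second rests on showing that too little rest mass is converted into kinetic energy to affect the decay.
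\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of large solutions of the massive Maxwell-Klein-Gordon equations on Minkowski space $(\R^{3+1},m)$, where $m=\mathrm{diag}(-1,1,1,1)$. The unknowns are a real $1$-form $A$ and a complex function $\phi$. With $D_\mu=\pa_\mu+iA_\mu$ and $F=dA$, the equations are
\begin{equation}\label{MKG}\tag{mMKG}
\pa^\nu F_{\mu\nu}=\Im(\phi\,\overline{D_\mu\phi}),\qquad D^\mu D_\mu\phi=\phi .
\end{equation}
They are invariant under gauge and Poincar\'e transformations. Write $E_i=F_{0i}$, $H_i={}^*F_{0i}$ and
\begin{equation}\label{dens}
\Sigma=|D_x\phi|^2+|E|^2+|H|^2,\qquad e=|\phi|^2+|D_t\phi|^2+\Sigma .
\end{equation}
The energy and the charge
\[
\E_0=\int_{\R^3}e\,dx,\qquad q_0=\frac1{4\pi}\int_{\R^3}\Im(\phi\,\overline{D_t\phi})\,dx
\]
do not depend on time.

Smooth data of any size give global solutions, by the work of Eardley and Moncrief \cite{EM}; see Klainerman and Machedon \cite{KM} for the finite energy theory. In the massless case the asymptotic behavior is also known. Small solutions were treated by Lindblad and Sterbenz \cite{LS}, and large ones by Yang \cite{Y} and Yang and Yu \cite{YY}. These results depend on the conformal symmetries, which the mass destroys.

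In the massive case, Psarelli \cite{P1} used the hyperboloidal method of Klainerman \cite{K} to obtain decay for small data with compactly supported scalar field. Klainerman, Wang and Yang \cite{KWY} removed the support restriction by treating the exterior of a light cone. Fang, Wang and Yang \cite{FWY} obtained decay in the whole spacetime and allowed a large Maxwell field. Chen \cite{C} found the precise asymptotics of small solutions, including a logarithmic phase correction. In all of these works the scalar field is small in the region where its decay is proved.

For a large scalar field, the results we know of are local in space. The multiplier of Morawetz \cite{M} gives integrated decay of the local energy and rules out stationary lumps; see Glassey and Strauss \cite{GS} and Psarelli \cite{P2}. This does not exclude a lump which wanders, or which forms again and again at different places. The field carries charges of both signs, and these attract each other. Moreover the Coulomb force has long range, so small energy is not known to give a global perturbation theory. The induction on energy used for defocusing Klein-Gordon equations, as in Nakanishi \cite{N}, therefore has no starting point.

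We prove a global dispersive estimate for all finite energy solutions. In spherical symmetry we go further and determine the asymptotic behavior of large solutions.

\subsection{Main results}

Throughout, a solution means a smooth solution of \eqref{MKG} on $\R^{3+1}$ with $\E_0<\infty$.

\begin{thm}[Dispersion]\label{thm1}
For every $2<p<6$ there are $q<\infty$ and $C<\infty$, depending only on $p$, such that every solution satisfies
\begin{equation}\label{main1}
\|\phi\|_{L^q_tL^p_x(\R\times\R^3)}\le C\,\E_0^{1/2}.
\end{equation}
Moreover $\|\phi(t)\|_{L^p(\R^3)}\to0$ as $t\to\pm\infty$.
\end{thm}

We call a solution spherically symmetric if, in some smooth gauge, $\phi=\phi(t,r)$ and $A=A_t(t,r)dt+A_r(t,r)dr$, where $r=|x|$. Then
\[
F=\sE\,dt\wedge dr,\qquad \sE=\frac{\fq}{r^2},\qquad \fq(t,r)=\int_0^r\Im(\phi\,\overline{D_t\phi})\,r'^2dr' .
\]
In $\{t>r\}$ we use the coordinates $t=\tau\cosh y$, $r=\tau\sinh y$, and we write $\mathcal H_\tau$ for the hyperboloids of constant $\tau$. Since $F=\tau\sE\,d\tau\wedge dy$ and $\fq$ is bounded, we can choose there the gauge
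\begin{equation}\label{gauge}
A=\frac{V}{\tau}\,d\tau,\qquad V(\tau,y)=\int_y^\infty\frac{\fq(\tau,y')}{\sinh^2y'}\,dy' .
\end{equation}

\begin{thm}[Asymptotic completeness]\label{thm2}
Consider a spherically symmetric solution such that, for some $\gamma_0>1$,
\begin{equation}\label{data}
\int_{t=0}(1+r)^{\gamma_0}\big(|\phi|^2+|D_t\phi|^2+|D_x\phi|^2\big)\,dx<\infty .
\end{equation}
\begin{itemize}
\item[(1)] With respect to the induced volume, and with $C$ depending on the solution,
\[
\int_{\mathcal H_\tau}\big(\tau^{-2}|D_y\phi|^2+\sE^2\big)\le C\tau^{-1},\qquad\tau\ge1 .
\]
\item[(2)] There are functions $a_\pm(y)$ which carry all of the energy,
\begin{equation}\label{energyid}
8\pi\int_0^\infty\big(|a_+|^2+|a_-|^2\big)\cosh y\,\sinh^2y\,dy=\E_0,
\end{equation}
and which describe the solution as follows. Set
\[
\fq_\infty(y)=\int_0^y\big(|a_-|^2-|a_+|^2\big)\sinh^2y'\,dy',\qquad
V_\infty(y)=\int_y^\infty\frac{\fq_\infty(y')}{\sinh^2y'}\,dy',
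\]
\[
\phi_\pm=\tau^{-3/2}e^{\pm i\tau-iV_\infty(y)\log\tau}a_\pm(y)\ \text{ for }r<t,\qquad\phi_\pm=0\ \text{ for }r\ge t .
\]
Then $\fq(\tau,\cdot)\to\fq_\infty$ uniformly as $\tau\to\infty$. In the gauge \eqref{gauge}, as $t\to\infty$,
\begin{equation}\label{main2}
\|\phi-\phi_+-\phi_-\|_{L^2(\R^3)}+\sum_{\mu=0}^3\big\|D_\mu\phi-i(\pa_\mu\tau)(\phi_+-\phi_-)\big\|_{L^2(\R^3)}\longrightarrow0 .
\end{equation}
\end{itemize}
\end{thm}

In $\{r\ge t\}$ the integrands in \eqref{main2} are $|\phi|^2$ and $|D_\mu\phi|^2$, so no gauge is needed there.

\begin{remark}
Theorem \ref{thm1} excludes solitary waves, breathers and all other persistent or recurrent concentrations of the scalar field, whatever their trajectory. Real solutions of the free Klein-Gordon equation, with $A=0$, solve \eqref{MKG}. They show that $p=2$ is not allowed and that finite energy alone gives no rate of decay.
\end{remark}

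\begin{remark}
The proof of Theorem \ref{thm1} uses only the facts in Section \ref{s:id} and the inequality $|\pa|\phi||\le|D\phi|$. It therefore applies without change to a massive scalar field, without self-interaction, coupled to a Yang-Mills field with compact gauge group.
\end{remark}

\begin{remark}
Condition \eqref{data} asks that the scalar part of the lowest order weighted energy of \cite{KWY} be finite. By \eqref{main2} we have $\fq_\infty(\infty)=q_0$. Since $\tau\int_{\mathcal H_\tau}\sE^2=4\pi\int_0^\infty\fq^2\sinh^{-2}y\,dy$, the rate in part (1) is optimal whenever $q_0\neq0$.
\end{remark}

\begin{remark}
The exponent $q$ that we obtain is very large. We do not prove asymptotic completeness without symmetry, and we do not prove the pointwise rate $t^{-3/2}$ for large solutions, even with symmetry.
\end{remark}

We now describe the proofs. For Theorem \ref{thm1} we regard the solution in a spacetime tube as a cloud of mass $M$ whose velocity, relative to the axis of the tube, is of size $\si$. We give the tube the weight $\si M^2$. Around any point of the tube we use the multiplier generated by $(\si^2t^2+|x|^2)^{1/2}$. For $\si=1$ this is essentially the multiplier of Nakanishi \cite{N}, and we observe that the Maxwell field contributes with the right sign for all $\si\le1$. It follows that, in all but a bounded number of dyadic annuli, the cloud moves almost radially away from the point. Such an annulus can be covered by tubes of much smaller weight. Inside the light cone we follow the cloud and reduce $\si$. In directions of speed much larger than $\si$, and near or outside the light cone, we reduce $M$. A counting argument disposes of the remaining annuli. The division of scales into good and bad ones by a monotonicity formula comes from the quantitative stratification of Cheeger and Naber \cite{CN}.

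For Theorem \ref{thm2} the model is the pseudoconformal estimate for the Hartree equation \cite{HO}. Its analogue here would say that the energy on $\mathcal H_\tau$, less the rest mass, decays like $\tau^{-1}$. The obstacle is that the rest mass is not conserved, because opposite charges can annihilate. We introduce a quantity $\X$ which measures the excess energy. A normal form, in the spirit of Shatah \cite{S}, and a Morawetz estimate at the length scale $\X^{-5/12}$ bound the error over a dyadic time interval by $\X^{13/12}$. Since $13/12>1$, it is enough to know that $\X$ is small at one late time, and this holds for data of any size. We then obtain the asymptotic profile by adapting the argument of Tsutsumi and Yajima \cite{TY}, which upgrades weak convergence to strong convergence, to a long range phase. For recent work on large data completeness for long range Schr\"odinger equations, see \cite{GO}.

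\section{Preliminaries and energy identities}

We fix a smooth even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. In Sections \ref{s:id}, \ref{s:tube} and \ref{s:thm1} the implicit constants are absolute. Elsewhere they may depend on the solution and on $\gamma_0$.

\subsection{Energy identities}\label{s:id}

Inertial coordinates are those obtained from the standard ones by a Poincar\'e transformation, reflections included. The densities $e$ and $\Sigma$ are defined by \eqref{dens} in any such coordinates. Let
\begin{gather*}
T^F_{\mu\nu}=F_{\mu\alpha}F_\nu{}^\alpha-\tfrac14m_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta},\qquad
\Theta_{\mu\nu}=T^F_{\mu\nu}+\Re(D_\mu\phi\,\overline{D_\nu\phi}),\\
T_{\mu\nu}=\Theta_{\mu\nu}-\tfrac12m_{\mu\nu}\big(D^\alpha\phi\,\overline{D_\alpha\phi}+|\phi|^2\big).
\end{gather*}
The tensor $T$ is divergence free, and $e=2T(\pa_t,\pa_t)$. Both $T$ and $T^F$ are nonnegative on pairs of future causal vectors. The equation for $\phi$ gives $\Box|\phi|^2=2(D^\alpha\phi\,\overline{D_\alpha\phi}+|\phi|^2)$. Hence, for $\zeta\in C_c^\infty(\R^{3+1})$,
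\begin{align}
\iint\zeta\big(|\phi|^2+|D_x\phi|^2-|D_t\phi|^2\big)&=\frac12\iint|\phi|^2\,\Box\zeta,\label{lag}\\
\iint\Theta^{\mu\nu}\pa_\mu\pa_\nu\zeta&=\frac14\iint|\phi|^2\,\Box^2\zeta .\label{vir}
\end{align}
The components satisfy
\begin{equation}\label{comp}
0\le\Theta_{00}\le e,\qquad|\Theta_{0j}|=|T_{0j}|\les(e\Sigma)^{1/2},\qquad|\Theta_{ij}|\les\Sigma .
\end{equation}
Let $\Pi_{ij}=\delta_{ij}-x_ix_j/r^2$. From $T^F_{ij}=\frac12\delta_{ij}(|E|^2+|H|^2)-E_iE_j-H_iH_j$ we get
\begin{equation}\label{pos}
\Theta^{ij}\delta_{ij}\ge\tfrac12\Sigma,\qquad\Theta^{ij}\Pi_{ij}\ge0 .
\end{equation}
Finally, with $\Om_{0i}=t\pa_i+x_i\pa_t$, $L=\pa_t+\pa_r$ and $\Lb=\pa_t-\pa_r$, we set
\begin{equation}\label{Kdef}
\K=\sum_i\Theta(\Om_{0i},\Om_{0i})=\sum_i|D_{\Om_{0i}}\phi|^2+\tfrac12(t+r)^2T^F(L,\pa_t)+\tfrac12(t-r)^2T^F(\Lb,\pa_t).
\end{equation}
The second equality holds because $T^F$ is traceless. Each term on the right is nonnegative.

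\subsection{Estimates in a tube}\label{s:tube}

A \emph{tube} $\Q$ is specified by inertial coordinates $Z=(t,x)$ and two numbers
\[
0<\si\le1,\qquad R\ge1/\si .
\]
As a set, $\Q=\{\|Z\|_\si<R\}$, where $\|Z\|_\si^2=\si^2t^2+|x|^2$. We put $\Q^*=\{\|Z\|_\si<100R\}$ and define the mass and the weight of the tube by
\[
M(\Q)=\frac\si R\iint_{\Q^*}\big(e+\si^{-2}\Sigma\big),\qquad w(\Q)=\si M(\Q)^2 .
\]
Here $e$ and $\Sigma$ are computed in the coordinates of the tube.

\begin{lem}\label{l:tube}
Let $\Q$ be a tube and $M=M(\Q)$. Translate its coordinates so that the origin is an arbitrary point of $\Q$. Then
\begin{align}
\int_{|x|\le30R}e(t,x)\,dx&\les M&&\text{for }\si|t|\le30R,\label{ta}\\
\iint_{\si|t|\le10R,\ |x|\le\rho}\big(\Sigma+\rho^{-2}|\phi|^2\big)&\les\rho\si M&&\text{for }1\le\rho\le10R,\label{tb}\\
\iint_{\|Z\|_\si\le10R}\frac{\K}{(\si^{-1}+\|Z\|_\si)^3}&\les\frac M\si .\label{tc}
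\end{align}
\end{lem}

\begin{proof}
The cylinder $\{\si|t|\le60R,\ |x|\le60R\}$ lies in $\Q^*$. On the interval $\si|t|\le30R$ the function $\int\chi(r/30R)\,e\,dx$ has mean $O(M)$. Its total variation is also $O(M)$, by the local conservation of energy and the bound $|T_{0j}|\les\si(e+\si^{-2}\Sigma)$. This proves \eqref{ta}.

Let $\zeta=\chi(\si t/10R)\chi(r/10R)$, and let $a$ be one of
\[
a_1=(\rho^2+r^2)^{1/2},\qquad a_2=(\si^{-2}+\si^2t^2+r^2)^{1/2}.
\]
On the support of $\zeta$ we have $a\les R$, $|\nabla_xa|\le1$ and $|\pa_ta|\le\si$. By \eqref{comp},
\[
\big|\Theta^{\mu\nu}\big(\pa_\mu\pa_\nu(\zeta a)-\zeta\,\pa_\mu\pa_\nu a\big)\big|\les\si^2R^{-1}\big(e+\si^{-2}\Sigma\big).
\]
Also $|\Box^2(\zeta a)-\zeta\,\Box^2a|\les R^{-3}+\si^2R^{-2}\les\si^2R^{-1}$, where the term $\si^2R^{-2}$ accounts for $\pa_t^2\zeta\,\Delta a_1$. Applying \eqref{vir} to $\zeta a$, we obtain
\begin{equation}\label{locvir}
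\iint\zeta\Big(\Theta^{\mu\nu}\pa_\mu\pa_\nu a-\frac14|\phi|^2\,\Box^2a\Big)=O(\si M).
\end{equation}
For $a_1$ we have $\pa_i\pa_ja_1=a_1^{-3}(\rho^2\delta_{ij}+r^2\Pi_{ij})$ and $\Box^2a_1=-15\rho^4a_1^{-7}$. With \eqref{pos} this gives \eqref{tb}. For $a_2$ we compute
\[
a_2^3\,\Theta^{\mu\nu}\pa_\mu\pa_\nu a_2=\Theta^{00}+\si^{-2}\Theta^{ij}\delta_{ij}+r^2\Theta^{ij}\Pi_{ij}+\si^2\K\ \ge\ \si^2\K .
\]
Moreover $|\Box^2a_2|\les a_2^{-3}$, and by \eqref{ta}
\[
\iint\zeta|\phi|^2a_2^{-3}\les M\int_\R(\si^{-2}+\si^2t^2)^{-3/2}\,dt\les\si M .
\]
Thus \eqref{locvir} gives \eqref{tc}.
\end{proof}

\subsection{The energy flux in spherical symmetry}

In the rest of this section the solution is as in Theorem \ref{thm2}. Conservation of energy gives $|\fq|\les1$, so $|\sE|\les r^{-2}$. The function $\varphi=r\phi$ satisfies $(D_t^2-D_r^2+1)\varphi=0$. We use the null coordinates $u=\frac12(t-r)$ and $v=\frac12(t+r)$. The next lemma is a version of \cite[Proposition 1]{KWY}.

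\begin{lem}\label{l:flux}
If $u_0\ge1$ and $\mathcal C$ is a spacelike curve in $\{t\ge0,\ u\le u_0\}$, then
\[
\int_{\mathcal C}\max(v-2u_0,0)\,\big(|D_L\varphi|^2|dv|+|\varphi|^2|du|\big)\les u_0 .
\]
\end{lem}

\begin{proof}
The energy flux $\int(|D_L\phi|^2+|\phi|^2)r^2dv$ through an outgoing cone is $O(1)$. For $u\le-1$ it is $O(|u|^{-\gamma_0})$. Indeed, the divergence of $T-T^F$ is $O(|\sE||\phi||D\phi|)$, and $|\sE|\les(1+t)^{-2}$ outside such a cone, so this follows from \eqref{data} and Gronwall's inequality.

Put $k=\max(v-2u_0,0)$. Where $k>0$ and $u\le u_0$ we have $r\ge v/2\ge1$. Since $D_{\Lb}D_L\varphi=(i\sE-1)\varphi$,
\[
\big|\pa_u(k|D_L\varphi|^2)+\pa_v(k|\varphi|^2)\big|\les r^2\big(|D_L\phi|^2+|\phi|^2\big).
\]
As $\gamma_0>1$, the integral of the right side over $\{t\ge0,\ u\le u_0\}$ is $O(u_0)$. We integrate over the part of the past of a compact piece of $\mathcal C$ lying in $\{t\ge0\}$. The null boundaries contribute with a good sign, $k$ vanishes near the axis, and the term at $t=0$ is bounded by \eqref{data}.
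\end{proof}

Taking $u_0=\eta t$, we obtain
\begin{equation}\label{cone}
\int_{r\ge(1-\eta)t}\big(|\varphi|^2+|D_L\varphi|^2\big)(t,r)\,dr\les\eta\qquad\text{for }0<\eta\le\tfrac18,\quad t\ge1/\eta .
\end{equation}

Inside the light cone we use the gauge \eqref{gauge} and set
\[
\psi=\tau^{1/2}r\phi,\qquad\dot\psi=D_\tau\psi,\qquad P=-i\tau^{-1}\pa_y,\qquad s=\tau y .
\]
We extend $\psi$, $\fq$, $\sE$ and $r$ as odd functions of $y\in\R$, and $V$ as an even function. We write $\|\cdot\|$ for the norm of $L^2(\R,dy)$ and $\ip{f,g}=\Re\int f\bar g\,dy$. The equations become
\begin{equation}\label{red}
D_\tau\dot\psi+\Big(1+P^2+\frac1{4\tau^2}\Big)\psi=0,\qquad
\pa_y\fq=\Im\big(\psi\,\overline{\dot\psi}\big),\qquad
\pa_\tau\fq=-\frac1\tau\Re(\bar\psi\,P\psi).
\end{equation}

On $\mathcal H_1$ we have $2v=e^y$, $2u=e^{-y}$, $\pa_\tau+\pa_y=2vL$ and $\pa_\tau-\pa_y=2u\Lb$. The ordinary energy flux through $\mathcal H_1$ shows that $\varphi$ and $uD_{\Lb}\varphi$ are square integrable in $y>0$. Lemma \ref{l:flux} with $u_0=1$ shows the same for $vD_L\varphi$. So $(\psi,\dot\psi)\in H^1\times L^2$ at $\tau=1$. Since $V$ and $\pa_yV$ are bounded on bounded $\tau$-intervals, the linear theory gives $(\psi,\dot\psi)\in C([1,\infty);H^1\times L^2)$. This justifies the integrations by parts below.

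The energy density
\[
\sw=|\dot\psi|^2+\Big(1+\frac1{4\tau^2}\Big)|\psi|^2+|P\psi|^2+\tau r^2\sE^2
\]
satisfies
\begin{equation}\label{locen}
\pa_\tau\sw-\frac2{\tau^2}\,\pa_y\Re\big(\overline{\dot\psi}\,\pa_y\psi\big)=-\frac1\tau\Big(2|P\psi|^2+\frac{|\psi|^2}{2\tau^2}+\tau r^2\sE^2\Big).
\end{equation}
Thus $\int\sw\,dy$ decreases. With $U=\int\tau r^2\sE^2dy$ we also get
\begin{equation}\label{weak}
\int_1^\infty\big(\|P\psi\|^2+U\big)\frac{d\tau}\tau<\infty .
\end{equation}

\subsection{Commutators}

We will use Hardy's inequality in the form
\begin{equation}\label{hardy}
\int\om\,|f/s|^2\,dy\le4\int\om\,|Pf|^2\,dy,
\end{equation}
where $f\in H^1$ is odd and $\om\ge0$ is even and nonincreasing in $|y|$. It follows from the case $\om=1$, since $\om(y)^{1/2}|f(y)|\le\int_0^{|y|}\om^{1/2}|f'|$.

Let $\cR=(1+P^2)^{-1}$, $\vartheta=\cR\dot\psi$ and $\xi=P\vartheta$. Then $\vartheta$ is odd, $\xi$ is even, and $\dot\psi=\vartheta+P\xi$. The \emph{excess energy} is
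\[
\X=\|P\psi\|^2+\|\xi\|^2+\|P\xi\|^2+2U .
\]
It is bounded and continuous. We have
\[
\dot P:=[D_\tau,P]=\sE-\tau^{-1}P,\qquad[D_\tau,P\cR]=\cR\dot P\cR-P\cR\dot PP\cR .
\]
For odd $h$, duality and \eqref{hardy} give $\|P\cR h\|\le2\|sh\|$. Hence, for odd $f$,
\begin{equation}\label{comm}
\|[D_\tau,P\cR]f\|\les\tau^{-1}\|P\cR f\|+\|\sE\,\cR f\|+\|s\sE\,P\cR f\| .
\end{equation}
In particular, by \eqref{red},
\begin{equation}\label{xi}
D_\tau\xi=-P\psi+g,\qquad\|g\|\les\tau^{-1}\X^{1/2}+\|\sE\vartheta\|+\|s\sE\xi\| .
\end{equation}

\begin{lem}\label{l:ids}
Let $\mathcal N=\ip{\sE\vartheta,\xi}-\ip{\sE\psi,P\psi}$, and let $\om(y)$ be real, bounded and Lipschitz. Then
\begin{align}
\frac d{d\tau}(\tau\X)+2\|\xi\|^2&=\|\xi\|^2+\|P\xi\|^2-\|P\psi\|^2-\frac1{2\tau}\ip{P\psi,\xi}+2\tau\mathcal N,\label{Xid}\\
\frac d{d\tau}\ip{\om P\psi,\xi}&=\int\om\big(|\xi|^2+|P\xi|^2-|P\psi|^2\big)dy\notag\\
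&\qquad+\ip{P\xi,(P\om)\xi}+\ip{\om\dot P\psi,\xi}+\ip{\om P\psi,g}.\label{equi}
\end{align}
\end{lem}

\begin{proof}
We can write $\X=\int\sw\,dy+U-(1+\frac1{4\tau^2})\|\psi\|^2-\ip{\cR\dot\psi,\dot\psi}$. By \eqref{red},
\[
U'=-\frac U\tau-2\ip{\sE\psi,P\psi},\qquad
\frac d{d\tau}\ip{\cR\dot\psi,\dot\psi}=-2\ip{\psi,\dot\psi}-\frac{\ip{\cR\psi,\dot\psi}}{2\tau^2}-2\ip{\dot P\vartheta,\xi}.
\]
Together with \eqref{locen} this gives
\[
\X'=-\frac2\tau\big(\|P\psi\|^2+\|\xi\|^2+U\big)-\frac1{2\tau^2}\ip{P\psi,\xi}+2\mathcal N,
\]
which is \eqref{Xid}. Identity \eqref{equi} follows from \eqref{xi} and $D_\tau P\psi=\xi+P^2\xi+\dot P\psi$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s:thm1}

For a point $X\in\R^{3+1}$ define
\[
\fp(X)=\inf\{\si M(\Q):\ \Q\text{ is a tube containing }X\},
\]
where $\si$ is the parameter of $\Q$. This function is upper semicontinuous. The tubes with $\si=1$ in translates of the standard coordinates have $M\les\E_0$, so $\fp\les\E_0$. The main step is the following estimate.

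\begin{prop}\label{p:main}
There is an absolute constant $N\ge2$ such that $\iint_{\R^{3+1}}\fp^{2N}\les\E_0^{2N}$.
\end{prop}

\subsection{Tubes of smaller weight}

Fix a tube $\Q$ with $M=M(\Q)>0$ and a point $X\in\Q$. Translate the coordinates so that $X$ is the origin. For $\rho=2^j/\si\le2R$, $j=0,1,\dots$, set
\[
\mathcal A_\rho(X)=\{\rho\le\|Z\|_\si<2\rho\},\qquad
\mathcal A^*_\rho=\{\rho/2\le\|Z\|_\si\le3\rho\},\qquad
\delta_\rho(X)=\frac1{\si\rho}+\frac\si{M\rho^3}\iint_{\mathcal A^*_\rho}\K .
\]
The annuli $\mathcal A_\rho(X)$ and the \emph{core} $\{\|Z\|_\si<1/\si\}$ cover $\Q$. By \eqref{tc},
\begin{equation}\label{sumdelta}
\sum_\rho\delta_\rho(X)\les1 .
\end{equation}

\begin{lem}\label{l:neck}
There is an absolute constant $\delta_0>0$ with the following property. If $\delta=\delta_\rho(X)\le\delta_0$ and $Y\in\mathcal A_\rho(X)$, then there is a tube $\Q'$ such that
\[
\{\|Z-Y\|_\si<\delta\rho\}\subset\Q',\qquad w(\Q')\le\delta^{1/400}w(\Q)\le\tfrac12w(\Q).
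\]
\end{lem}

\begin{proof}
Set $\lambda=\delta^{1/320}$, $\kappa=\lambda^4$ and $\ep=\kappa^{20}=\delta^{1/4}$. Since $\delta_0$ is small, it suffices to obtain $w(\Q')\les\lambda w(\Q)$. We have \eqref{ta}, and from \eqref{tb} and the definition of $\delta$,
\begin{equation}\label{ann}
\iint_{\mathcal A_\rho^*}\Sigma\les\rho\si M,\qquad
\iint_{\mathcal A_\rho^*}\rho^{-2}\K\le\frac{\delta\rho M}\si,\qquad
\rho\ge\si\rho\ge\frac1\delta .
\end{equation}
Write $Y=(t_0,x_0)$. After a reflection we may assume $t_0\ge0$. We consider three cases:
\begin{itemize}
\item[(i)] $|x_0|\le(1-\kappa)t_0$ and $\si t_0\ge\kappa\rho$;
\item[(ii)] $\si\le\lambda$ and $\si t_0\le4\lambda\rho$;
\item[(iii)] $\si>\lambda$ and $|x_0|>(1-\kappa)t_0$.
\end{itemize}
One of them always holds. If $|x_0|>(1-\kappa)t_0$, then $t_0\le4\rho$, so (ii) or (iii) holds. If $\si t_0<\kappa\rho$, then either (ii) holds, or $\si>\lambda$ and $t_0<\lambda^3\rho<|x_0|$, which is (iii). In each case $\Q'$ will be centered at $Y$, and primes refer to its coordinates.

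\medskip
\emph{Case (i).} Let $\beta=x_0/t_0$. Then $|\beta|\le2\si/\kappa$ and $(1-|\beta|^2)^{-1/2}\le\kappa^{-1/2}$. Let $Z'$ be the coordinates centered at $Y$ and boosted with velocity $\beta$. By the formula for a boost, each of $\|Z'\|_\si$ and $\|Z-Y\|_\si$ is at most $C\kappa^{-3/2}$ times the other. Choose
\[
\si'=\ep\si,\qquad R'=\kappa^2\ep^2\rho .
\]
Then $\si'R'\ge\kappa^2/\ep\ge1$. Since $\ep\|Z'\|_\si\le\|Z'\|_{\si'}\le\|Z'\|_\si$, the tube $\Q'$ contains the required ball, and
\[
\Q'^*\subset B:=\{\|Z-Y\|_\si<\ep\rho\}\subset\mathcal A_\rho^* .
\]
On $B$ we have $|x/t-\beta|\les\kappa^{-2}\ep\si$ and $t\ge t-r\gtrsim\kappa^2\rho/\si$. Therefore $e'\les\kappa^{-1}e$ and, by \eqref{Kdef},
\[
\Sigma'\les\kappa^{-1}\big(|D_x\phi+\beta D_t\phi|^2+|E|^2+|H|^2\big)\les\kappa^{-5}\si^2\big(\rho^{-2}\K+\ep^2e\big).
\]
By \eqref{ta}, $\iint_Be\les\ep\rho M/\si$. With \eqref{ann} we get $\iint_B(e'+\si'^{-2}\Sigma')\les\kappa^{-5}\ep\rho M/\si$. Thus $M(\Q')\les\kappa^{-7}M$ and $w(\Q')\les\ep\kappa^{-14}w(\Q)\le\lambda w(\Q)$.

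\medskip
\emph{Case (ii).} We only translate the coordinates, and choose
\[
\si'=\si/\lambda\le1,\qquad R'=\rho/1000 .
\]
Then $\si'R'\ge1$. Since $\|\cdot\|_\si\le\|\cdot\|_{\si'}\le\lambda^{-1}\|\cdot\|_\si$, the tube $\Q'$ contains the required ball, and the double $B=\{\|Z-Y\|_{\si'}<\rho/5\}$ of $\Q'^*$ lies in $\mathcal A_\rho^*$. On $B$ we have $|t|\le5\rho/\si'$ and $r\ge\rho/2$. From $x_iD_t\phi=D_{\Om_{0i}}\phi-tD_i\phi$ we get $|D_t\phi|^2\les\rho^{-2}\K+\si'^{-2}\Sigma$. So by \eqref{ann},
\[
\iint_B\big(|D_t\phi|^2+\si'^{-2}\Sigma\big)\les\lambda^2\rho M/\si .
\]
Apply \eqref{lag} with a cutoff supported in $B$ and equal to $1$ on $\Q'^*$. Its right side is $O(\rho^{-2}\cdot\rho M/\si)$ by \eqref{ta}, and $\rho^{-2}\le\lambda^2$. Hence $\iint_{\Q'^*}|\phi|^2\les\lambda^2\rho M/\si$ as well. Thus $M(\Q')\les\lambda M$ and $w(\Q')\les\lambda w(\Q)$.

\medskip
\emph{Case (iii).} Here $|x_0|\approx\rho$. Rotate so that $x_0=(|x_0|,0,0)$, and put
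\[
\theta=t_0/|x_0|\in[0,1+2\kappa],\qquad\ell=\pa_t+\pa_1,\qquad\underline\ell=\pa_t-\pa_1 .
\]
Let $B\subset\mathcal A_\rho^*$ be the Euclidean ball of radius $\kappa\rho$ about $Y$, and let $B'$ be the concentric ball of half that radius. By \eqref{ta} and \eqref{ann},
\[
\iint_Be\les\kappa\rho M,\qquad\iint_B\rho^{-2}\K\le\kappa^3\rho M .
\]
On $B$ the coefficients of $|x_0|^{-1}\Om_{01}-(\pa_t+\theta\pa_1)$ are $O(\kappa)$. Hence $\iint_B|D_t\phi+\theta D_1\phi|^2\les\kappa^3\rho M$, and by Cauchy-Schwarz
\[
\iint_B\big||D_t\phi|^2-\theta^2|D_1\phi|^2\big|\les\kappa^2\rho M .
\]
Apply \eqref{lag} with a cutoff supported in $B$ and equal to $1$ on $B'$. Since $(\kappa\rho)^{-2}\le\kappa$ and $(1-\theta)^2\le1-\theta^2+C\kappa$, we find
\[
\iint_{B'}\big(|\phi|^2+|D_2\phi|^2+|D_3\phi|^2+(1-\theta)^2|D_1\phi|^2\big)\les\kappa^2\rho M .
\]
The same bound follows for the square of $D_\ell\phi=(D_t\phi+\theta D_1\phi)+(1-\theta)D_1\phi$. On $B$ we also have $L=\ell+O(\kappa)$ and $t+r\gtrsim\rho$, so $T^F(\ell,\pa_t)\les\rho^{-2}\K+\kappa e$. Now
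\[
2T(\ell,\pa_t)=|D_\ell\phi|^2+|D_2\phi|^2+|D_3\phi|^2+|\phi|^2+2T^F(\ell,\pa_t),
\]
and we conclude that $\iint_{B'}T(\ell,\pa_t)\les\kappa^2\rho M$.

Boost in the $x_1$ direction so that $\pa_{t'}=\frac12(\lambda^{-1}\ell+\lambda\underline\ell)$, and choose
\[
\si'=1,\qquad R'=\lambda\kappa\rho/200\ge1 .
\]
The boost changes Euclidean lengths by at most a factor $\lambda^{-1}$. Hence $\Q'^*\subset B'$, and $\Q'$ contains $\{\|Z-Y\|_\si<\lambda^2R'\}$, which contains the required ball. Since $T(\ell,\ell)$ and $T(\ell,\underline\ell)$ are nonnegative with sum $2T(\ell,\pa_t)$,
\[
\Sigma'\le e'\les\lambda^{-2}T(\ell,\pa_t)+\lambda^2e .
\]
Thus $\iint_{B'}e'\les\lambda^2\kappa\rho M$. It follows that $M(\Q')\les\lambda M$ and $w(\Q')\les\lambda^2M^2\le\lambda w(\Q)$.
\end{proof}

\subsection{The covering argument}

\begin{proof}[Proof of Proposition \ref{p:main}]
Let $N=2000+k$, with $k\geq0$ to be chosen. For $\eta>0$ let $\mu$ be the finite measure $\fp^{2N}dxdt$ restricted to the set $\{\fp\ge\eta,\ |t|+|x|\le1/\eta\}$. Let $\Lambda$ be the least constant such that
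\[
\mu(\Q)\le\Lambda\,w(\Q)^N\qquad\text{for all tubes }\Q .
\]
It is finite, because $\mu(\Q)>0$ implies $w(\Q)\ge(\si M(\Q))^2\ge\eta^2$. We will bound $\Lambda$ independently of $\eta$. Until $k$ is chosen, no constant depends on it.

Fix a tube with $\mu(\Q)>0$ and a point $X\in\Q$. Call $\mathcal A_\rho(X)$ \emph{good} if $\delta=\delta_\rho(X)\le\delta_0$, and \emph{bad} otherwise. By Lemma \ref{l:neck} a good annulus is covered by $O(\delta^{-4})$ tubes $\Q'$ with $w(\Q')^N\le\delta^52^{-k}w(\Q)^N$. So its $\mu$-measure is $O(\delta2^{-k}\Lambda w(\Q)^N)$. The core has volume $O(\si^{-5})$, and $\fp^{2N}\le\si^Nw(\Q)^N$ on $\Q$. Let $G(X)$ be the union of the core and the good annuli around $X$. Then \eqref{sumdelta} gives
\begin{equation}\label{good}
\mu(\Q\cap G(X))\les(1+2^{-k}\Lambda)\,w(\Q)^N\qquad\text{for all }X\in\Q .
\end{equation}

We claim that there is an absolute constant $n$ such that any $X_1,\dots,X_n\in\Q$ satisfy $X_j\in G(X_i)$ for some $i\ne j$. By \eqref{sumdelta}, each point has at most $J$ bad annuli, where $J$ is an absolute integer. Measure distances with $\|\cdot\|_\si$. Every finite set $S$ has a subset with at least $|S|/C_0$ elements and diameter at most $\frac18\operatorname{diam}S$, where $C_0$ is an absolute integer. Take $n=2C_0^J$ and suppose the claim fails. The points are then distinct, and we obtain sets
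\[
\{X_1,\dots,X_n\}=S_0\supset S_1\supset\dots\supset S_J,\qquad|S_J|\ge2,
\]
whose diameters satisfy $d_{l+1}\le d_l/8$. Take $X\in S_J$. For each $0\le l\le J$ some point of $S_l$ lies at a distance between $d_l/2$ and $d_l$ from $X$. These $J+1$ points lie outside $G(X)$, and hence in $J+1$ different bad annuli around $X$. This contradiction proves the claim.

The functions $\delta_\rho(X)$ are continuous, so the relation $X'\in G(X)$ is measurable. Apply the claim and Fubini's theorem to the product measure on $\Q^n$. This gives
\[
\mu(\Q)^n\le n^2\,\mu(\Q)^{n-1}\sup_{X\in\Q}\mu(\Q\cap G(X)).
\]
With \eqref{good} we conclude that $\Lambda\le C_1(1+2^{-k}\Lambda)$ for an absolute constant $C_1$. Choosing $2^k\ge2C_1$, we get $\Lambda\le2C_1$.

Finally take the tube with $\si=1$ in the standard coordinates, for which $w\les\E_0^2$. Let $R\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Decay estimates for the scalar field}

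We return to the standard coordinates. Fix $t$ and put $f=|\phi(t,\cdot)|$, so that $\|f\|_{H^1}^2\le\E_0$. We first show that
\begin{equation}\label{ball}
\int_{B(x,h)}f^2\les h\,\fp(t,x)+h^2\int_{B(x,h)}|\nabla f|^2\qquad\text{for }x\in\R^3,\quad0<h\le1 .
\end{equation}
Let $\Q$ be a tube containing $(t,x)$, and let $(t',x')$ be its coordinates, translated to this point. Estimate \eqref{tb} with $\rho=5$ and identity \eqref{lag} give $\iint_{|t'|,|x'|\le3}e'\les\si M(\Q)$. By the local energy inequality,
\[
\int_{t'=0,\ |x'|\le1}e'\,dx'\les\si M(\Q).
\]
The hyperplane $\{t'=0\}$ and the slice of constant $t$ contain a common spacelike $2$-plane through $(t,x)$, on which they induce the same metric. Let $\mathcal D$ be the unit disc about $(t,x)$ in this plane. The trace theorem in $\{t'=0\}$, applied to $|\phi|$, gives $\int_{\mathcal D}f^2\les\si M(\Q)$. We now integrate along the normals to $\mathcal D$ in the slice of constant $t$. Taking the infimum over $\Q$, we obtain \eqref{ball}.

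Let $b(t)=\|\fp(t,\cdot)\|_{L^{2N}(\R^3)}$ and tile $\R^3$ by cubes $I$ of side $h/2$. Each cube contains a point where $\fp\les h^{-3/(2N)}b\le h^{-1}b$. So by \eqref{ball},
\begin{equation}\label{cube}
\int_If^2\les b+h^2\int_{5I}|\nabla f|^2 .
\end{equation}
The Gagliardo-Nirenberg inequality on $I$ reads
\[
\int_If^{10/3}\les\Big(\int_If^2\Big)^{2/3}\int_I\big(|\nabla f|^2+h^{-2}f^2\big).
\]
We sum separately over the cubes where the first term, or the second term, dominates in \eqref{cube}. This yields
\[
\int_{\R^3}f^{10/3}\les b^{2/3}h^{-2}\E_0+h^{4/3}\E_0^{5/3}.
\]
We may assume $\E_0>0$. If $b\le\E_0$ we take $h=(b/\E_0)^{1/5}$, or let $h\to0$ when $b=0$. If $b>\E_0$ we use the Sobolev inequality instead. In all cases
\[
\|\phi(t)\|_{L^{10/3}}\les\E_0^{1/2}\big(b(t)/\E_0\big)^{2/25}.
\]
Proposition \ref{p:main} now gives \eqref{main1} for $p=10/3$ and $q=25N$. The other values of $p$ follow by interpolation with the energy bounds in $L^\infty_tL^2_x$ and $L^\infty_tL^6_x$.

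The function $|\phi|$ is Lipschitz in $t$ with values in $L^2$, and it is bounded in $L^6$. Hence $\|\phi(t)\|_{L^p}$ is uniformly continuous. As it lies in $L^q(\R)$, it tends to zero. This proves Theorem \ref{thm1}.\qed

\section{Proof of Theorem \ref{thm2}}

\subsection{Decay of the excess energy}

\begin{prop}\label{p:decay}
We have $\X(\tau)\les\tau^{-1}$ for $\tau\ge1$, and
\begin{equation}\label{int}
\int_1^\infty\big(\|P\cR\psi\|^2+\|P\cR\dot\psi\|^2\big)\,d\tau<\infty .
\end{equation}
\end{prop}

This gives part (1) of Theorem \ref{thm2}, since the integral there equals $2\pi(\|P\psi\|^2+\tau^{-2}\|\psi\|^2+U)$. We begin with some pointwise bounds.

\begin{lem}\label{l:pt}
For $\tau\ge1$ and $y\neq0$,
\begin{gather*}
|s\sE|\les\min\big(\|P\psi\|,\ (1+|s|)\X,\ \X^{3/8}|s|^{-1/2},\ |s|^{-1}\big),\\
|\phi|^2\les\min\big(\X|s|^{-1},\ \X^{1/2}s^{-2}\big).
\end{gather*}
\end{lem}

\begin{proof}
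Let $y>0$, so that $r\ge s$ and $|s\sE|\le|\fq|/r$. Recall that $\fq$, $\|\psi\|$ and $\|\dot\psi\|$ are bounded. By \eqref{red} and \eqref{hardy},
\[
|\fq|\les s\|P\psi\|\,\|\dot\psi\|_{L^2(0,y)},\qquad\|\dot\psi\|_{L^2(0,y)}\les s\|\xi\|+\|P\xi\| .
\]
This gives the first two bounds for $s\sE$, and $|\fq|\les1$ gives the last. Next, $|\psi|^2\les\tau\min(s\X,\X^{1/2})$, and $|\phi|^2=|\psi|^2/(\tau r^2)$. This gives the bounds for $\phi$. Finally, since $r$ increases with $y$,
\[
\fq^2\le2r\,\|\fq/r\|\,\|\psi\|_{L^\infty}\|\dot\psi\|\les r\,(U/\tau)^{1/2}\,(\tau\X^{1/2})^{1/2}\les r\X^{3/4},
\]
which gives the third bound for $s\sE$.
\end{proof}

\begin{lem}\label{l:step}
There is $\ep_0>0$ with the following property. If $1\le\tau_0\le\tau_1\le2\tau_0$ and $\bX:=\tau_0^{-1}+\sup_{[\tau_0,\tau_1]}\X\le\ep_0$, then
\[
\tau_1\X(\tau_1)+2\int_{\tau_0}^{\tau_1}\|\xi\|^2d\tau\le\tau_0\X(\tau_0)+C\tau_0\bX^{13/12}.
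\]
\end{lem}

\begin{proof}
All time integrals are over $[\tau_0,\tau_1]$. Set
\[
S=\bX^{-5/12},\qquad\om(y)=\Big(1+\frac{\tau_0|y|}S\Big)^{-3/2},\qquad
\fm(\tau)=\int\om\big(|P\psi|^2+|\xi|^2+|P\xi|^2\big)dy\le\bX .
\]
Since $\bX S^{3/2}=\bX^{3/8}$, Lemma \ref{l:pt} implies
\begin{equation}\label{Eom}
|\sE|+|\phi|^2\les\bX\om\quad\text{for }|s|\ge1,\qquad|s\sE|\les\bX\om\quad\text{for }|s|\le4 .
\end{equation}
As $s^2|\sE|\les1$, we also have $|s\sE|^2\les\bX\om$ for all $s$. Hence, by \eqref{hardy} and \eqref{xi},
\begin{equation}\label{gbound}
\|\sE\psi\|+\|\dot P\psi\|+\|g\|\les(\bX\fm)^{1/2}+\tau_0^{-1}\bX^{1/2}\les\bX .
\end{equation}

\emph{Step 1: a Morawetz estimate.} Let $k(y)=\int_0^y\om$ and $\mathcal I=\ip{\dot\psi,\,k\pa_y\psi+\frac12\om\psi}$. Since $|k|+|y|\om\les S/\tau_0$, inequality \eqref{hardy} gives $|\mathcal I|\les S\bX^{1/2}=\bX^{1/12}$. From \eqref{red}, $[D_\tau,\pa_y]=i\tau\sE$ and $\psi(\tau,0)=0$ we get
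\[
-\mathcal I'=\frac2{\tau^2}\int_0^\infty\Big(\om|\pa_y\psi|^2-\frac14\om''|\psi|^2\Big)dy-\frac1\tau\int_0^\infty\fq^2\Big(\frac k{\sinh^2y}\Big)'dy .
\]
There is no boundary term from $\fq$ because $\fq=O(y^3)$ at the axis. The last term has a good sign, since $k/y$ and $y/\sinh^2y$ decrease. For the first term we use the Hardy inequality
\[
\int_0^\infty(1+z)^{-3/2}|f'|^2dz\ge\frac{25}{16}\int_0^\infty(1+z)^{-7/2}|f|^2dz,\qquad f(0)=0 .
\]
In the variable $z=\tau_0y/S$ the coefficient coming from $\frac14\om''$ is $\frac{15}{16}$. So $-\mathcal I'\ge\frac25\int\om|P\psi|^2dy$, and $\iint\om|P\psi|^2\les\bX^{1/12}$.

Now integrate \eqref{equi} in time, using $|P\om|\les\om/S$ and \eqref{gbound}. We obtain
\[
\int\fm\,d\tau\les\bX^{1/12}+\bX+\big(S^{-1}+\bX^{1/2}\big)\int\fm\,d\tau .
\]
For small $\ep_0$ this gives
\begin{equation}\label{mor}
\int\fm\,d\tau\les\bX^{1/12}.
\end{equation}

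\emph{Step 2: a normal form.} Let $\zeta=1-\chi(\tau_0y)$ and $\mathcal Z=\ip{\zeta\sE\psi,\xi}$. By \eqref{gbound}, $|\mathcal Z|\les\bX^{3/2}$. Using $\dot\psi=\vartheta+P\xi$ and \eqref{xi}, we compute
\begin{align*}
\mathcal N-\mathcal Z'={}&\ip{(1-\zeta)\sE\vartheta,\xi}-\ip{(1-\zeta)\sE\psi,P\psi}\\
&-\ip{\zeta\sE P\xi,\xi}-\ip{\zeta\sE\psi,g}-\ip{\zeta(\pa_\tau\sE)\psi,\xi}.
\end{align*}
The function $1-\zeta$ is supported in $|s|\le4$, and $\zeta$ is supported in $|s|\ge1$. So the first three terms are $O(\bX\fm)$, by \eqref{Eom} and \eqref{hardy}. For the fourth we use \eqref{gbound}. For the fifth we note that, by \eqref{red},
\[
|(\pa_\tau\sE)\psi|\le2\tau^{-1}|\sE\psi|+|\phi|^2|P\psi|,
\]
and use \eqref{gbound} and \eqref{Eom}. Altogether $|\mathcal N-\mathcal Z'|\les\bX\fm+\tau_0^{-1}\bX^{3/2}$. Integrating $\tau\mathcal Z'$ by parts and using \eqref{mor}, we find
\begin{equation}\label{Nbound}
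\Big|\int\tau\mathcal N\,d\tau\Big|\les\tau_0\bX^{13/12}.
\end{equation}

\emph{Step 3: conclusion.} Subtract \eqref{equi} with $\om=1$ from \eqref{Xid}. By \eqref{gbound},
\[
\frac d{d\tau}\big(\tau\X-\ip{P\psi,\xi}\big)+2\|\xi\|^2=2\tau\mathcal N+O(\bX^{3/2}).
\]
We integrate, and use \eqref{Nbound} and $|\ip{P\psi,\xi}|\le\bX\le\tau_0\bX^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:decay}]
The first bound of Lemma \ref{l:pt}, with \eqref{hardy} and \eqref{xi}, gives $\|\dot P\psi\|+\|g\|\les\tau^{-1}+\|P\psi\|$. So \eqref{equi} with $\om=1$ yields
\[
\|\xi\|^2+\|P\xi\|^2=\frac d{d\tau}\ip{P\psi,\xi}+O\big(\tau^{-1}+\|P\psi\|\big).
\]
Together with \eqref{weak}, this shows that the mean of $\X$ over $[\tau,2\tau]$ tends to zero.

We can therefore choose $\tau_*$ so that, with $\tau_j=2^j\tau_*$ and $x_j=\tau_j^{-1}+\X(\tau_j)$, the number $x_0$ is as small as we wish. Suppose $x_j\le x_0$. Lemma \ref{l:step} on $[\tau_j,\tau]$ gives $\bX\le x_j+C\bX^{13/12}$ as long as $\bX\le\ep_0$. By continuity, $\bX\le2x_j$ up to $\tau=\tau_{j+1}$. Hence
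\[
\tau_{j+1}x_{j+1}+2\int_{\tau_j}^{\tau_{j+1}}\|\xi\|^2d\tau\le\tau_jx_j\big(1+Cx_j^{1/12}\big).
\]
In particular $x_{j+1}\le\frac34x_j$, so the argument continues for all $j$, and $\prod_j(1+Cx_j^{1/12})$ converges. It follows that $\tau_jx_j$ is bounded. Thus $\X\les\tau^{-1}$, and summing in $j$ gives $\int_1^\infty\|\xi\|^2d\tau<\infty$.

Now \eqref{comm}, \eqref{xi} and Lemma \ref{l:pt} give $\|g\|+\|[D_\tau,P\cR]\psi\|\les\tau^{-1}$. Therefore
\[
\frac d{d\tau}\ip{\xi,P\cR\psi}=\|\xi\|^2-\ip{P\psi,P\cR\psi}+O(\tau^{-3/2}).
\]
Since $\ip{P\psi,P\cR\psi}\ge\|P\cR\psi\|^2$, integration completes the proof of \eqref{int}.
\end{proof}

\subsection{Asymptotics on the hyperboloids}

Define
\[
h_\pm=\tfrac12e^{\mp i\tau}(\psi\mp i\dot\psi),\qquad
\Phi(\tau,y)=\int_1^\tau V(\tau',y)\frac{d\tau'}{\tau'},\qquad
z_\pm=e^{i\Phi}h_\pm,
\]
and write $h=(h_+,h_-)$ and $z=(z_+,z_-)$. Then
\[
\psi=e^{i\tau}h_++e^{-i\tau}h_-,\qquad\dot\psi=i(e^{i\tau}h_+-e^{-i\tau}h_-),\qquad\pa_y\fq=|h_-|^2-|h_+|^2 .
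\]

\begin{prop}\label{p:conv}
As $\tau\to\infty$, $z(\tau)$ converges in $L^2$ to a limit $c=(c_+,c_-)$.
\end{prop}

\begin{proof}
We have $2\|z\|^2=\|\psi\|^2+\|\dot\psi\|^2=\int\sw\,dy+O(\tau^{-1})$, so $\|z\|$ has a limit $\nu$. By Proposition \ref{p:decay}, $\|\psi\|_{H^1}\les\tau^{1/2}$. By \eqref{int} there is a sequence $\tau_n\to\infty$ along which
\begin{equation}\label{seq}
\tau_n^{1/2}\|P\cR h(\tau_n)\|\to0,\qquad\|(1-\cR)h(\tau_n)\|\les\X(\tau_n)^{1/2}\to0 .
\end{equation}

\emph{Step 1: no mass accumulates at $y=0$.} Multiplying \eqref{locen} by $\chi(y/d)$, we get for $\tau\ge\tau_n$
\[
\int_{|y|\le d}\sw(\tau)\,dy\le\int_{|y|\le2d}\sw(\tau_n)\,dy+Cd^{-1}\tau_n^{-1/2}.
\]
Take $d=K\tau_n^{-1/2}$ with $K$ fixed. By \eqref{hardy}, $\|\cR h\|_{L^2(|y|\le2d)}\les K\tau_n^{1/2}\|P\cR h\|$ at $\tau_n$. So by \eqref{seq} the right side is $o(1)+C/K$ as $n\to\infty$. Since $K$ is arbitrary,
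\begin{equation}\label{noatom}
\lim_{d\to0}\ \limsup_{\tau\to\infty}\int_{|y|\le d}|h|^2dy=0 .
\end{equation}

\emph{Step 2: weak convergence.} By \eqref{red},
\[
\pa_\tau z_\pm=\pm\frac i{2\tau^2}\,e^{i\Phi\mp i\tau}\Big(\frac14-\pa_y^2\Big)\psi .
\]
Let $f\in H^1$ vanish for $|y|\le d$. We have $|\pa_yV|\les d^{-2}$ on its support. After one integration by parts, for $\tau''\ge\tau'$,
\begin{equation}\label{cook}
\begin{split}
\big|\ip{z(\tau'')-z(\tau'),e^{i\Phi(\tau')}f}\big|
&\les\int_{\tau'}^\infty\tau^{-3/2}\Big(\|f\|_{H^1}+d^{-2}\|f\|\log\frac\tau{\tau'}\Big)d\tau\\
&\les\tau'^{-1/2}\big(\|f\|_{H^1}+d^{-2}\|f\|\big).
\end{split}
\end{equation}
Take $f=e^{-i\Phi(\tau')}f_0$ with $f_0\in C_c^\infty(\R\setminus\{0\})$. The right side is then $O(\tau'^{-1/2}\log\tau')$. Hence $z(\tau)$ has a weak limit $c$.

\medskip
\emph{Step 3: strong convergence.} Fix $d$ and let $f_n=(1-\chi(y/d))\,\cR h(\tau_n)$. By \eqref{seq}, $\|f_n\|_{H^1}=o(\tau_n^{1/2})$. Apply \eqref{cook} with $\tau'=\tau_n$ and $\tau''\to\infty$. Using \eqref{seq} again, we find
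\[
\ip{c,e^{i\Phi(\tau_n)}f_n}=\int\big(1-\chi(y/d)\big)|h(\tau_n)|^2dy+o(1).
\]
The left side is at most $\|c\|\nu+o(1)$. Let $n\to\infty$ and then $d\to0$. By \eqref{noatom} we get $\|c\|\nu\ge\nu^2$. So no norm is lost in the weak limit, and the convergence is strong.
\end{proof}

It follows that $\fq(\tau,y)\to\fq_\infty(y)=\int_0^y(|c_-|^2-|c_+|^2)$ uniformly. By \eqref{red}, $\|\pa_\tau\fq\|_{L^1}\les\tau^{-3/2}$. Hence $\|\fq-\fq_\infty\|_{L^1}\les\tau^{-1/2}$ and $|V-V_\infty|\les\tau^{-1/2}y^{-2}$. Therefore the limit
\begin{equation}\label{phase}
\Phi_\infty(y)=\lim_{\tau\to\infty}\big(\Phi(\tau,y)-V_\infty(y)\log\tau\big)
\end{equation}
exists for $y\ne0$. We define
\[
a_\pm=\frac{e^{-i\Phi_\infty}c_\pm}{\sinh y}.
\]
With this choice $\fq_\infty$ and $V_\infty$ are as in the statement of Theorem \ref{thm2}.

\subsection{Asymptotics in the energy norm}

It remains to prove \eqref{energyid} and \eqref{main2}. On a slice $t=t_1$ we have $\tau=t_1/\cosh y$ and $dx=4\pi\tau r^2dy/\cosh y$.

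\medskip
\emph{Step 1: the region $y\le y_0$.} Choose $c^\ep\in C_c^\infty(\R\setminus\{0\})$ with $\|c-c^\ep\|\le\ep$. Let
\[
\psi^\ep=e^{-i\Phi}\big(e^{i\tau}c_+^\ep+e^{-i\tau}c_-^\ep\big),\qquad\dot\psi^\ep=D_\tau\psi^\ep,
\]
so that $D_\tau\dot\psi^\ep=-\psi^\ep$. Put
\[
\sw^\ep=|\dot\psi-\dot\psi^\ep|^2+|\psi-\psi^\ep|^2+\frac{|\psi|^2}{4\tau^2}+|P\psi|^2+\tau r^2\sE^2 .
\]
By Propositions \ref{p:decay} and \ref{p:conv}, $\limsup_{\tau\to\infty}\int\sw^\ep dy\les\ep^2$. By \eqref{red} and \eqref{locen},
\[
\pa_\tau\sw^\ep-\frac2{\tau^2}\,\pa_y\Re\big(\overline{(\dot\psi-\dot\psi^\ep)}\,\pa_y\psi\big)\le\frac2{\tau^2}\big(|\pa_y\dot\psi^\ep||\pa_y\psi|+|\dot\psi^\ep||\psi|\big).
\]
For $\tau\ge2$ the $L^1(dy)$ norm of the right side is at most $C_\ep\tau^{-3/2}\log\tau$. Integrate over the region $\{t_1/\cosh y_0\le\tau\le t_1/\cosh y\}$. On its upper boundary $|d\tau/dy|\le\tau\tanh y_0$, so the flux there is at least $(1-\tanh y_0)\int\sw^\ep dy$. Thus
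\[
\limsup_{t_1\to\infty}\int_{t=t_1,\ |y|\le y_0}\sw^\ep\,dy\le C_{y_0}\ep^2 .
\]
Let $\ep\to0$, and use \eqref{phase} and dominated convergence. We find that
\[
\psi-\tau^{1/2}r(\phi_++\phi_-),\qquad\dot\psi-i\tau^{1/2}r(\phi_+-\phi_-),\qquad P\psi,\qquad\tau^{1/2}r\sE
\]
tend to zero in $L^2((0,y_0),dy)$ on the slices $t=t_1$.

The same is true of $\psi/s$. This is clear for $y\ge d>0$. For $y\le d\le1$, the derivative of $|\psi|$ along the slice is at most $\tau(|P\psi|+y|\dot\psi|)$, so Hardy's inequality bounds the norm of $\psi/s$ there by $o(1)+O(d)$. Now
\[
\tau^{1/2}r\,D_\tau\phi=\dot\psi-\frac{3}{2\tau}\psi,\qquad\tau^{-1/2}r\,D_y\phi=iP\psi-\frac{\coth y}\tau\,\psi .
\]
Hence \eqref{main2} holds with the norms restricted to $r\le t\tanh y_0$, and $\sE\to0$ in $L^2$ there.

When we compute the energy of this region, the cross terms between $\phi_+$ and $\phi_-$ carry the factor $e^{\pm2it/\cosh y}$. They vanish in the limit by the Riemann-Lebesgue lemma. Since $1+(\pa_t\tau)^2+(\pa_r\tau)^2=2\cosh^2y$, we obtain
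\begin{equation}\label{inner}
\lim_{t\to\infty}\int_{r\le t\tanh y_0}e\,dx=8\pi\int_0^{y_0}\big(|a_+|^2+|a_-|^2\big)\cosh y\,\sinh^2y\,dy .
\end{equation}

\emph{Step 2: no energy travels at the speed of light.} We claim that
\begin{equation}\label{tight}
\lim_{\eta\to0}\ \limsup_{t\to\infty}\int_{r\ge(1-\eta)t}e\,dx=0 .
\end{equation}
By \eqref{cone} and $|\sE|\les r^{-2}$, it suffices to prove the corresponding statement for $\int|D_r\varphi|^2dr$.

For $t\ge2$ let $\tilde\varphi=(1-\chi(4r/t))\varphi$ and $f=(D_t^2-D_r^2+1)\tilde\varphi$. The function $f$ is supported in $t/4\le r\le t/2$, where $\tau\approx t$ and the cutoff depends only on $y$. So $|f|\les\tau^{-3/2}(|P\psi|+\tau^{-1}|\psi|)$. Proposition \ref{p:decay} gives $\iint_{t_1\le t\le2t_1}|f|^2\,dr\,dt\les t_1^{-2}$, and hence $f\in L^1_tL^2_r$.

The claim is gauge invariant, so we may use a gauge with $A_r=0$ on $r\ge t/4$. Extend $\tilde\varphi$ by zero, and $A_t$ as a constant in $r$, to $-\infty<r\le t/4$. Then $|\pa_rA_t|\les t^{-2}$. The vector $\Xi=(\tilde\varphi,\pa_r\tilde\varphi,D_t\tilde\varphi)$ is bounded in $L^2(\R,dr)$ and satisfies
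\[
D_t\Xi=\mathcal L\,\Xi+G,\qquad G=(0,\,i\sE\tilde\varphi,\,f)\in L^1_tL^2_r .
\]
Here $\mathcal L(\Xi_0,\Xi_1,\Xi_2)=(\Xi_2,\,\pa_r\Xi_2,\,\pa_r\Xi_1-\Xi_0)$ is skew-adjoint with constant coefficients. Let $\Delta_d$ denote the difference operator in $r$ with step $d>0$. The energy estimate for $\Delta_d\Xi$ gives
\[
\sup_{t\ge2}\|\Delta_d\Xi(t)\|_{L^2}\le\|\Delta_d\Xi(2)\|_{L^2}+\int_2^\infty\big(Cd\,t^{-2}+\|\Delta_dG\|_{L^2}\big)dt,
\]
and the right side tends to zero with $d$. Hence $d^{-1}\Delta_d\tilde\varphi\to\pa_r\tilde\varphi$ in $L^2$ as $d\to0$, uniformly in $t$. By \eqref{cone}, for large $t$ the norm of $d^{-1}\Delta_d\tilde\varphi$ on $r\ge(1-\eta)t$ is $O(\eta^{1/2}/d)$. Letting $\eta\to0$ and then $d\to0$ proves \eqref{tight}.

\medskip
Identity \eqref{energyid} follows from \eqref{inner}, \eqref{tight} and the conservation of energy. On the region $y\ge y_0$ of any slice we have
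\[
\int\big(1+|\pa\tau|^2\big)|\phi_\pm|^2dx=8\pi\int_{y_0}^\infty|a_\pm|^2\cosh y\,\sinh^2y\,dy,
\]
where $|\pa\tau|$ is the Euclidean length. This tends to zero as $y_0\to\infty$. Together with \eqref{tight} and Step 1, it gives \eqref{main2}. The proof of Theorem \ref{thm2} is complete.\qed

\end{document}
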